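\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\varepsilon}\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf 1}\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tU}{\widetilde U}\newcommand{\tW}{\widetilde W}
\newcommand{\tL}{\widetilde{\mathcal L}}
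\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Weak Langmuir turbulence for the Zakharov system]{Weak Langmuir turbulence for the Zakharov system in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Zakharov system on a large three-dimensional torus with Gaussian Langmuir data of amplitude $\ep$. Their spectrum lies in a spherical shell whose thickness is comparable to the small ion sound speed. We prove that, with overwhelming probability, the solution exists up to time $\tau\ep^{-2}$, stays close to a Gaussian field, and has a spectrum which follows the nonlinear kinetic equation of the Langmuir decay cascade. Here $\tau$ is any time up to which the kinetic equation has a smooth solution. No damping, noise or truncation is added to the system. For isotropic data $\tau$ is arbitrary and the spectrum condenses on finitely many spheres. The main step is a random matrix estimate without logarithmic loss for the linearized equation.
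\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The Zakharov system}
The Zakharov system
\begin{equation}\label{eq:Z}
i\partial_tu+\Delta u=Vu,\qquad \alpha^{-2}\partial_t^2V-\Delta V=\Delta|u|^2
\end{equation}
couples the envelope $u$ of the Langmuir oscillations in a plasma to the ion density perturbation $V$. The parameter $\alpha>0$ is the speed of ion sound. The system is Hamiltonian and reversible in time.

Its local theory is well developed, see \cite{BC,GTV} on $\R^d$ and \cite{K} on tori. Scattering has been proved for small radial data \cite{GN} and small localized data \cite{HPS} in dimension three, and below the ground state in dimension four \cite{CN}. Spitz \cite{S} studied the long time dynamics on $\R^3$ with random data. He showed that a suitably randomized final state of finite energy is almost surely attained by a solution. In these scattering results the interaction becomes negligible in the long run.

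Zakharov \cite{Z} introduced the system as a model of Langmuir \emph{turbulence}. There the random field fills a large volume and the interaction accumulates. The theory of weak turbulence predicts that a Langmuir wave repeatedly decays into a Langmuir wave of lower frequency and a sound wave, and that the spectrum obeys an irreversible kinetic equation, see \cite{ZMR,MRZ}. We are not aware of a previous rigorous derivation of a kinetic equation from \eqref{eq:Z}. This article gives one, for narrow spectra and on the whole lifespan of the kinetic solution.

\subsection{Randomization and the kinetic equation}
For the cubic Schr\"odinger equation, following \cite{LS,BGHS,CG}, Deng and Hani derived the wave kinetic equation at the kinetic time \cite{DH1} and then on its whole lifespan \cite{DH2}. For three-wave interactions, the works \cite{F,ST} reach the kinetic time with the help of noise, while \cite{ACG,Ma} stop a small power before it. The work \cite{dSST} on a Klein--Gordon system is close to ours in that its effective dynamics comes from the lowest order of the expansion.

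We now describe our setting. Fix $1<a<2$ and $b>2$, and put
\[
\alpha=\ep^a,\qquad L=\ep^{-b},\qquad \nu=(\alpha L^3)^{-1/2}
\]
for small $\ep>0$. We work on $(\R/2\pi L\Z)^3$ with normalized measure, so that $u=\sum_{k}\hat u(k)e^{ik\cdot x}$ with $k\in L^{-1}\Z^3$. We use the coordinates
\[
s_k=(|k|^2-1)/\alpha,\qquad \om_k=k/|k|.
\]
Let $A_0\in C_c^\infty(\R\times S^2)$ and let $g_k$ be independent standard complex Gaussians. The data are
\begin{equation}\label{eq:data}
u(0)=\ep\nu\sum_kA_0(s_k,\om_k)g_ke^{ik\cdot x},\qquad V(0)=\partial_tV(0)=0 .
\end{equation}
Since $\nu^2\sum_k$ approximates $\frac12\iint\dd s\dd\om$, the field $u(0)$ has size $\ep$ at each point. One decay changes $|k|^2$ by $O(\alpha)$, so the width of the shell is comparable to one step of the cascade. By scaling, it is equivalent to take sound speed $1$ and wave numbers $\alpha^{-1}+O(1)$.

With $r=|\om-\om'|$, the kinetic equation of the cascade is
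\begin{equation}\label{eq:kin}
\partial_tF(s,\om)=\frac\pi2F(s,\om)\int_{S^2}r\,\big[F(s+r,\om')-F(s-r,\om')\big]\dd\om',
\qquad F(0)=|A_0|^2 .
\end{equation}
The integral operator is bounded on $L^\infty$ and commutes with translations and rotations. Hence \eqref{eq:kin} has a smooth local solution, which continues as long as it is bounded. Its support does not change. We set
\[
\Phi(t,s,\om)=\frac12\int_0^\infty\Big(\iint r\sin(zr)\,e^{iz(s-s')}F(t,s',\om')\dd s'\dd\om'\Big)\dd z
\]
and $A=A_0\exp\big(i\int_0^t\Phi\big)$. The inner integral decays rapidly in $z$, so $\Phi$ and $A$ are smooth. Fourier inversion shows that the right-hand side of \eqref{eq:kin} is $-2F\Im\Phi$. Therefore $|A|^2=F$. We write $A_k(t)=A(t,s_k,\om_k)$ and define the Gaussian field
\[
Z(t,x)=\nu\sum_kA_k(t)g_ke^{ik\cdot x-i|k|^2t/\ep^2}.
\]

\subsection{Main results}
For $\xi\ne0$ let $\mathcal E(t,\xi)=\frac12\big(|\hat V|^2+(\alpha|\xi|)^{-2}|\partial_t\hat V|^2\big)(t,\xi)$ be the energy of a sound mode. Set $\delta=\alpha^{1/2}+\ep^2/\alpha$.

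\begin{thm}\label{thm:main}
Let $\tau>0$ be any time such that \eqref{eq:kin} has a smooth solution on $[0,\tau]$, and let $\eta>0$. For small $\ep$ there is an event $G$, with $\PP(G^c)=O(\ep^N)$ for every $N$, on which the solution $(u,V,\partial_tV)$ of \eqref{eq:Z}, \eqref{eq:data} exists in $C([0,\tau\ep^{-2}],H^2\times H^1\times L^2)$. Moreover, the following holds for all $t\in[0,\tau]$.
\begin{enumerate}
\item On $G$ we have $\|\ep^{-1}u(t\ep^{-2})-Z(t)\|_{L^\infty}\le\ep^{-\eta}\delta$.
\item The Langmuir spectrum satisfies
\[
\sum_k\Big|\ep^{-2}\E\big[\one_G|\hat u(t\ep^{-2},k)|^2\big]-\nu^2F(t,s_k,\om_k)\Big|\le\ep^{-\eta}\delta .
\]
\item For every even $\varphi\in C_c^\infty(\R^3)$, as $\ep\to0$,
\begin{multline*}
\frac1{\alpha\ep^2}\sum_{\xi\neq0}\varphi(\xi)\,\E\big[\one_G\mathcal E(t\ep^{-2},\xi)\big]\\
\longrightarrow\frac\pi4\int_0^t\!\!\iiint\varphi(\om-\om')\,r^2F(t',s+r,\om)F(t',s,\om')\dd s\dd\om\dd\om'\dd t' .
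\end{multline*}
\end{enumerate}
\end{thm}

Neither $\tau$ nor $A_0$ is assumed to be small. The theorem thus describes a change of order one in the spectrum, and a one-way transfer of energy to the sound field, in a reversible system.

\begin{rem}
In this regime the sound waves fill a ball in frequency space, while the Langmuir waves fill a thin shell. The occupation numbers of the sound waves are therefore smaller by a factor $\alpha$, and they do not appear in \eqref{eq:kin}. We do not derive the fully coupled three-wave kinetic system expected for broad spectra. The condition $a<2$ says that the kinetic time contains many sound periods, which is the usual condition for weak turbulence. The condition $a>1$ is a limitation of the proof.
\end{rem}

We now explain the ideas. During the kinetic time the sound field oscillates $\mu=\alpha\ep^{-2}$ times, and a direct stability estimate around $Z$ loses an exponential of a power of $\mu$. Random tensor estimates as in \cite{DNY} show that most of the linearized operator is small. One part is not small, because a perturbation correlated with $Z$ changes the spectrum and hence the growth rates in \eqref{eq:kin}. For this part the usual estimates lose a factor $\log(1/\ep)$, which would at best allow small $\tau$. We remove this loss by combining a large sieve inequality with the strong matrix chaos inequality of \cite{BLNvH}, which rests on \cite{BBvH}. Matrix inequalities were used to avoid diagrams in a linear problem in \cite{BDH}.

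As a result, the linearized equation can be solved to any polynomial accuracy by a polynomial of degree $o(\log(1/\ep))$ in the Gaussians. At such degrees, translation invariance and hypercontractivity allow us to multiply mean square bounds with almost no loss. This gives a very accurate approximate solution without any analysis of Feynman diagrams. A deterministic argument then deals with the loss of derivatives.

For isotropic data the theorem applies for every $\tau$, and the final state of the cascade is a line spectrum.

\begin{cor}\label{cor:lines}
Let $A_0\not\equiv0$ be independent of $\om$. Then $F$ is global. There are finitely many numbers $\sigma_j$, at mutual distance at least $2$, and masses $m_j>0$ such that
\[
\lim_{t\to\infty}\lim_{\ep\to0}\ \ep^{-2}\sum_k\varphi(s_k)|\hat u(t\ep^{-2},k)|^2=\sum_jm_j\varphi(\sigma_j)
\]
for all bounded continuous $\varphi$. The inner limit holds in probability.
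\end{cor}

Section~\ref{sec:prel} contains the function spaces and the counting estimates. Section~\ref{sec:lin} treats the linear operators with random coefficients. We construct the approximate solution in Section~\ref{sec:multi} and prove the main results in Section~\ref{sec:proof}.

\section{Reformulation and other preliminaries}\label{sec:prel}

\subsection{Notation and function spaces}
Constants may depend on $a,b,\tau$ and $A$, and $\ep$ is always sufficiently small. We put
\[
T=\ep^{-2},\quad \mu=\alpha T,\quad \Gamma=(\log T)^{1/2},\quad K=(\log T)^2,\quad n_0=\Big\lceil\frac{\log T}{\sqrt{\log\log T}}\Big\rceil .
\]
Then $\nu^2\mu=T/L^3$ and $\delta=\alpha^{1/2}+\mu^{-1}$. The assumptions on $a$ and $b$ give
\begin{equation}\label{eq:small}
\alpha\mu+\mu^{-1}+\mu^{1/2}\delta+T/L\le T^{-c}
\end{equation}
for some $c>0$. We write $x\lessapprox y$ if $x\le C_\eta T^\eta y$ for every $\eta>0$. For fixed $C$ and $N$ we have
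\begin{equation}\label{eq:n0}
K^C+e^{C\Gamma}+C^{n_0}\lessapprox1,\qquad (C/\Gamma)^{n_0}\lesssim T^{-N}.
\end{equation}
An event has \emph{overwhelming probability} if its complement has probability $O(T^{-N})$ for every $N$.

Let $\Pi$ be the Fourier projection to $|k|\le K$. Choose $s_*$ such that $A$ vanishes for $|s|\ge s_*-3$, and let $S=\{k\in L^{-1}\Z^3:|s_k|\le s_*\}$. Then $\nu^2\#S\lesssim1$, and $S$ contains all lattice points within distance $\alpha$ of the support of $k\mapsto A_k$.

Mixed norms $L^pL^q$ are taken over $[0,\tau]$ unless stated otherwise. Let $\chi_j(t)=e^{\pi ijt/\tau}$ and $\lambda_j=\Gamma+|j|$ for $j\in\Z$. We use Bourgain spaces with an exponential weight in time:
\begin{align*}
\|h\|_X^2&=\inf\Big\{\sum_j\lambda_j\|h_j\|_{L^2}^2:\ h(t)=e^{\Gamma t}e^{iTt\Delta}\sum_j\chi_j(t)h_j\text{ on }[0,\tau]\Big\},\\
\|f\|_Y^2&=\sum_j\lambda_j^{-1}\Big\|\int_0^\tau e^{-\Gamma t}\overline{\chi_j(t)}\,e^{-iTt\Delta}f(t)\dd t\Big\|_{L^2}^2 .
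\end{align*}
Both are Hilbert norms. Let $\cD=\partial_t-iT\Delta$ and $\cI f(t)=\int_0^te^{iT(t-t')\Delta}f(t')\dd t'$.

\begin{lem}\label{lem:XY}
We have $\|\cI f\|_X\lesssim\|f\|_Y$ and, for $2\le p<\infty$,
\begin{align*}
\|e^{-\Gamma t}h\|_{L^2L^2}&\lesssim\Gamma^{-1/2}\|h\|_X,&\|f\|_Y&\lesssim\Gamma^{-1/2}\|e^{-\Gamma t}f\|_{L^2L^2},\\
\|h\|_{L^pL^2}&\lessapprox\|h\|_X,&\|f\|_Y&\lesssim\|f\|_{L^{p'}L^2}.
\end{align*}
\end{lem}
\begin{proof}
On $[0,\tau]$, the function $e^{-\Gamma t}e^{-iTt\Delta}\cI f$ agrees with the $2\tau$-periodic convolution of $\one_{[0,\tau]}e^{-\Gamma t}$ and $\one_{[0,\tau]}e^{-\Gamma t}e^{-iTt\Delta}f$. The first factor has Fourier coefficients $O(\lambda_j^{-1})$, which gives the first bound. The others follow from Parseval's identity, the embedding $H^{1/2}\subset L^p$ on the circle, and duality.
\end{proof}

\subsection{Reduction to a cubic equation}
Set $U(t)=\ep^{-1}u(Tt)$ and
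\[
\cK_\pm\rho(t)=\mu\int_0^t|\nabla|e^{\pm i\mu(t-t')|\nabla|}\rho(t')\dd t',\qquad \cK=\frac{\cK_+-\cK_-}{2i}.
\]
The operator $\cK$ commutes with complex conjugation. Solving the wave equation gives $V(Tt)=-T^{-1}\cK(|U|^2)(t)$. Thus \eqref{eq:Z}, \eqref{eq:data} is equivalent to
\begin{equation}\label{eq:U}
\cD U=\cN(U,U,U),\quad U(0)=Z(0),\qquad \cN(U_1,U_2,U_3)=i\cK(U_1\overline{U_2})U_3 .
\end{equation}
We abbreviate $\cN(U)=\cN(U,U,U)$. The symbol of $\cK$ is $\mu\, m_{\mu(t-t')}$, where $m_z(\xi)=|\xi|\sin(z|\xi|)$. It satisfies
\begin{equation}\label{eq:symbol}
|\nabla^n_\xi m_z(\xi)|\lesssim_n\jb z^n\qquad(|\xi|\le10,\ z\ge0).
\end{equation}
Indeed, $m_z$ is a power series in $|\xi|^2$, we have $m_z(\xi)=z^{-1}m_1(z\xi)$, and $|\nabla^nm_1(\xi)|\lesssim_n\jb\xi$.

\subsection{Counting resonances}
In this subsection all frequencies are lattice points of modulus at most $K$. For a fixed sign let
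\[
\Omega(k,k')=|k|^2-|k'|^2\pm\alpha|k-k'| .
\]
Given a level $\ell\in\R$, we call a pair $(k,k')$ \emph{resonant} if $|\Omega(k,k')-\ell|\le1/T$.

\begin{lem}\label{lem:count}
The following holds uniformly in $\ell$.
\begin{enumerate}
\item If one member of a resonant pair is fixed, there are $\lessapprox L^3/T$ choices for the other member $p$. There are $\lesssim\theta L^3/T$ choices if $p\in S$ and $\om_p$ lies in a set whose $O(1/L)$-neighborhood in $S^2$ has area $\theta$.
\item For $\xi\ne0$ there are $\lessapprox L^3/(T|\xi|)$ resonant pairs with $k-k'=\xi$. Of these, $\lesssim\alpha L^3/(T|\xi|)$ have a member in $S$.
\end{enumerate}
\end{lem}
\begin{proof}
On a lattice cell $\Omega$ varies by $O(K/L)\ll1/T$, so it suffices to bound volumes. For (1), the ball $|p|\le\alpha$ has volume $O(\alpha^3)\le1/T$. Outside this ball, along each ray, $\Omega$ is a monotone function of $|p|^2$ with derivative at least $1/2$ in modulus. Now integrate in polar coordinates. In (2), the frequency $k'$ lies in a slab of width $O(1/(T|\xi|))$. A plane meets the ball of radius $K$ in area $O(K^2)$, and the shell in area $O(\alpha)$.
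\end{proof}

A \emph{flattening} of a tensor is a matrix obtained by dividing its indices into row and column indices. The matrix elements of $\cN$ are tensors with indices $k_0,\dots,k_3$, supported on $k_0-k_3=k_1-k_2=:\xi$, of the form
\begin{multline}\label{eq:tensor}
\cT=\frac{iT}{L^3}\int_0^\tau\!\!\int_0^tm_{\mu(t-t')}(\xi)\,e^{iT(|k_0|^2-|k_3|^2)t-iT(|k_1|^2-|k_2|^2)t'}\\
\times e^{i\beta t-i\beta't'}\phi(t)\psi(t')\dd t'\dd t .
\end{multline}
Here $\beta,\beta'\in[-T^5,T^5]$ are independent of the frequencies. The functions $\phi,\psi$ may depend on the frequencies and have $C^4$ norms $\lessapprox1$. We denote by $[i]$ the flattening with row index $k_i$, and by $[0i]$ the one with row indices $k_0,k_i$. Up to transposition these are all flattenings with nonempty rows and columns. Their operator norms are written $\|\cT\|_{[i]}$ and $\|\cT\|_{[0i]}$.

\begin{lem}\label{lem:flat}
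The following bounds hold for $\cT$ and for all its restrictions to smaller sets of indices.
\begin{enumerate}
\item If one index of the pair $\{k_0,k_3\}$ or of the pair $\{k_1,k_2\}$ is restricted to $S$, then $\|\cT\|_{[03]}\lessapprox\alpha^{1/2}$, and $\|\cT\|_{[i]}\lessapprox\alpha^{1/2}$ for both $k_i$ in the other pair.
\item Under the restrictions $k_1\in S$ and $|k_0-k_1|>\alpha$ we have $\|\cT\|_{[01]}\lessapprox\mu^{-1/2}$.
\item If $k_2$ and one of $k_1,k_3$ are restricted to $S$, then $\|\cT\|_{[02]}\lessapprox\delta^{1/8}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write the sine as two exponentials, and put $\theta=T\Omega(k_0,k_3)+\beta$ and $\theta'=T\Omega(k_1,k_2)+\beta'$, with the same sign in both. We have
\[
\Big|\int_0^\tau\!\!\int_0^te^{i\theta t-i\theta't'}\phi(t)\psi(t')\dd t'\dd t\Big|\lessapprox\jb{\theta'}^{-1}\big(\jb\theta^{-1}+\jb{\theta-\theta'}^{-1}\big).
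\]
For $\phi=\psi=1$ this is a direct computation. In general we extend $\phi,\psi$ to functions whose Fourier transforms are $\lessapprox\jb\cdot^{-4}$. The sum of the right-hand side over integers $|\theta|,|\theta'|\le T^6$ is $O(\log^2T)$. The norm of a matrix is at most that of any entrywise majorant. It therefore suffices to treat the tensor $\cB$ which equals $T|\xi|/L^3$ when $(k_0,k_3)$ and $(k_1,k_2)$ are resonant at two given levels, and vanishes otherwise.

(1) Any three indices determine the fourth. Hence $\|\cB\|_{[i]}^2$ is the largest sum of $\cB^2$ with $k_i$ fixed. We choose first the partner of $k_i$, which determines $\xi$, and then the other pair. Lemma~\ref{lem:count} gives $\|\cB\|_{[i]}^2\lessapprox\alpha$. The flattening $[03]$ is a direct sum over $\xi$ of constant rectangular blocks. By Lemma~\ref{lem:count}(2) each block has norm $\lessapprox\alpha^{1/2}$.

For (2) and (3) we use Schur's test. By Lemma~\ref{lem:count}(1), all row and column sums of $[01]$ and $[02]$ are $\lessapprox1$. We improve the column sums.

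(2) Fix $k_2,k_3$, and let $\zeta=k_3-k_2=k_0-k_1$. Then
\[
\Omega(k_0,k_3)-\Omega(k_1,k_2)=2\zeta\cdot(k_1-k_2).
\]
As $k_1=\om_{k_1}+O(\alpha)$, the direction $\om_{k_1}$ lies in a slab of width $O(\alpha+(T|\zeta|)^{-1})=O(\mu^{-1})$. Such a slab meets $S^2$ in area $O(\mu^{-1})$. The column sums are thus $\lessapprox\mu^{-1}$.

(3) Fix $k_1,k_3$, and let $P=k_1+k_3=k_0+k_2$. Adding the two resonance conditions gives
\[
P\cdot k_2\mp\alpha|k_1-k_2|=\text{const}+O(1/T).
\]
If $|P|\ge\alpha^{1/2}$, then $\om_{k_2}$ lies in a slab of width $O(K\alpha^{1/2})$. If $|P|<\alpha^{1/2}$, then $k_1=\om_{k_1}+O(\alpha^{1/2})$, and therefore
\[
\alpha^{-1}P\cdot\om_{k_2}\mp|\om_{k_1}-\om_{k_2}|-\text{const}=O(\delta).
\]
Consider a meridian $\om_{k_2}=\cos(2\gamma)\om_{k_1}+\sin(2\gamma)\om^\perp$, $0\le\gamma\le\pi/2$. On it $|\om_{k_1}-\om_{k_2}|=2\sin\gamma$. So the left-hand side is $e^{-2i\gamma}$ times a polynomial of degree at most four in $e^{i\gamma}$, with one coefficient of modulus $1$. Factoring the polynomial shows that its modulus is $\gtrsim\min(1,d)^4$, where $d$ is the distance from $e^{i\gamma}$ to its zeros. Hence $\om_{k_2}$ lies in a set of area $O(\delta^{1/4})$. Moving $\om_{k_2}$ by $O(1/L)$ only changes the constants in these conditions. In both cases the column sums are $\lessapprox\delta^{1/4}$.
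\end{proof}

\section{Linear estimates with random coefficients}\label{sec:lin}

\subsection{Probabilistic estimates}
A \emph{polynomial field} is a polynomial of degree $O(n_0)$ in the quantities $g_ke^{ik\cdot x}$, $k\in S$, and their conjugates, whose coefficients are smooth deterministic functions of $t$. Its frequencies are $O(n_0)$ and its law is invariant under translations in $x$. This class is closed under conjugation, products, $\cI$ and $\cK_\pm$.

For a normed space $\mathcal X$ we write $\|f\|_{\mathcal X,*}=(\E\|f\|_{\mathcal X}^2)^{1/2}$, and we abbreviate $\|f(t)\|_*=\|f(t)\|_{L^2,*}$. Gaussian hypercontractivity \cite[Chapter~5]{J} states that a polynomial $f$ of degree at most $d$ with values in a Hilbert space satisfies
\begin{equation}\label{eq:hyper}
(\E\|f\|^p)^{1/p}\le(p-1)^{d/2}(\E\|f\|^2)^{1/2},\qquad 2\le p<\infty .
\end{equation}
For $d=O(n_0)$ and fixed $p$, the constant is $\lessapprox1$.

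\begin{lem}\label{lem:poly}
Let $f,f'$ be polynomial fields.
\begin{enumerate}
\item We have $\|ff'(t)\|_*\lessapprox\|f(t)\|_*\|f'(t)\|_*$ and $\|\cK_\pm f(t)\|_*\lessapprox\mu\int_0^\tau\|f(t')\|_*\dd t'$.
\item Let $\mathcal S:\mathcal X\to\mathcal X'$ be a random real-linear operator between Hilbert spaces. Assume that $\|\mathcal S\|\le T^C(1+\max_S|g_k|)^2$ always, and that $\|\mathcal S\|\le\Lambda$ with overwhelming probability, where $\Lambda\ge T^{-1}$. Then $\|\mathcal Sf\|_{\mathcal X',*}\le2\Lambda\|f\|_{\mathcal X,*}$.
\item Assume that $\big\|\|f(t)\|_*\big\|_{L^p_t}\lessapprox\Lambda$ for every $p<\infty$, where $T^{-1}\le\Lambda\le T^C$, and that $\|\partial_tf\|_{L^2L^2,*}\le T^C$. Then for every $\eta>0$ we have $\|f\|_{L^\infty L^\infty}\le T^\eta\Lambda$ with overwhelming probability.
\end{enumerate}
\end{lem}
\begin{proof}
By translation invariance, $\|f(t)\|_*^2=\E|f(t,0)|^2$. The first bound in (1) thus follows from \eqref{eq:hyper} with $p=4$. The second follows from the frequency support. In (2), the contribution of the exceptional event is at most $T^{-2}\|f\|_{\mathcal X,*}$ by H\"older's inequality and \eqref{eq:hyper}.

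In (3), the field has polynomially many Fourier modes. By \eqref{eq:hyper} and Markov's inequality, it is with overwhelming probability H\"older continuous of order $1/2$ in $(t,x)$, with a constant bounded by a fixed power of $T$. This implies $\|f\|_{L^\infty L^\infty}\lesssim\Lambda+T^{C'/p}\|f\|_{L^pL^p}$ with $C'$ independent of $p$. Translation invariance and \eqref{eq:hyper} give $\E\|f\|_{L^pL^p}^p\lessapprox\Lambda^p$. We conclude by Markov's inequality with $p$ large.
\end{proof}

In particular, $\|Z\|_{L^\infty L^\infty}\le T^\eta$ with overwhelming probability.

Next let $\cA$ be a deterministic tensor with two matrix indices and one or two random indices, each taking at most $T^C$ values. With $g^\sharp$ and $g^\flat$ each standing for $g$ or $\bar g$, consider the random matrix
\[
M=\sum_p\cA_pg_p^\sharp\qquad\text{or}\qquad M=\sum_{p,q}\cA_{pq}\big(g_p^\sharp g_q^\flat-\E g_p^\sharp g_q^\flat\big).
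\]
Let $\sigma(\cA)$ be the largest norm of a flattening which separates the two matrix indices. Let $v(\cA)$ be the largest norm of a flattening with both matrix indices on one side and at least one index on the other.

\begin{lem}\label{lem:chaos}
With probability at least $1-e^{-K}$,
\[
\|M\|\lesssim\min\big\{K\sigma(\cA),\ \sigma(\cA)+K^2v(\cA)\big\}.
\]
\end{lem}
\begin{proof}
The iterated and the iterated strong noncommutative Khintchine inequalities \cite[Section~2.3]{BLNvH} state the following. If $M$ is a real Gaussian matrix chaos of order $n$, with an independent Gaussian vector for each random index, and all indices take at most $D$ values, then
\[
\E\|M\|\lesssim_n(\log 2D)^{n/2}\sigma(\cA),\qquad \E\|M\|\lesssim_n\sigma(\cA)+(\log 2D)^{(n+2)/2}v(\cA).
\]
We reduce to this case by taking real and imaginary parts and by decoupling. For the latter, let $Q$ be bilinear and let $x,x'$ be independent standard Gaussian vectors. Jensen's inequality and a rotation by $\pi/4$ give
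\[
\E\|Q(x,x)-\E Q(x,x)\|\le\E\|Q(x,x)-Q(x',x')\|\le2\E\|Q(x,x')\| .
\]
Now apply the expectation bounds to the direct sum of $J=\lceil e^K\rceil$ independent copies of $M$. Its flattenings have the same norms as those of $\cA$, and $\log 2D\lesssim K$. If $\Lambda$ is the resulting bound, then $\PP(\|M\|\le2\Lambda)^J\ge1/2$. Hence $\PP(\|M\|>2\Lambda)\le1/J$.
\end{proof}

\begin{rem}\label{rem:j}
We represent operators on $X$ and $Y$ by matrices, using the functions $\chi_j$ in time and the Fourier basis in space. Each time index $j$ then carries a factor $\lambda_j^{-1/2}$. We use two facts repeatedly.

First, on the event $\|Z\|_{L^\infty L^\infty}\le T^\eta$ with $\eta$ small, all operators in this section have norm at most $T$ when $X$ and $Y$ are replaced by $L^2L^2$. The indices $|j|>T^4$ therefore contribute $\lessapprox T^{-1}$, and we discard them.

Second, the norm of a block matrix is at most the $\ell^2$ sum of the norms of its blocks, and $\sum_{|j|\le T^4}\lambda_j^{-1}\lesssim\log T$. Up to a factor $\log T$, flattenings may thus be estimated with the time indices fixed.
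\end{rem}

\subsection{The wave equation with a random source}
The trivial bound for $\cK$ is $\mu$. One factor $Z$ improves it to $\mu^{1/2}$.

\begin{lem}\label{lem:wave}
With overwhelming probability, for all $h$ and $\rho$,
\[
\|\cK_\pm(\bar Z\,\Pi h)\|_{L^\infty L^2}\lessapprox\mu^{1/2}\|h\|_X,\qquad \|\Pi(Z\cK\rho)\|_Y\lessapprox\mu^{1/2}\|\rho\|_{L^2L^2}.
\]
\end{lem}
\begin{proof}
Fix $t$. The map $h\mapsto\cK_\pm(\bar Z\Pi h)(t)$ is a Gaussian matrix with indices $\xi$ and $(j,k_1)$, and random index $k_2\in S$. For fixed $j$ its tensor is supported on $\xi=k_1-k_2$. One integration by parts bounds the entries by
\[
\lessapprox\nu\mu|\xi|\,\jb{T\Omega(k_1,k_2)-\pi j/\tau}^{-1}.
\]
The squared norms of the two flattenings in $\sigma$ are the largest sums of the squared entries with $\xi$ fixed and with $k_1$ fixed. By Lemma~\ref{lem:count} both are $\lessapprox\nu^2\mu^2L^3/T=\mu$. Lemma~\ref{lem:chaos} gives the first bound at time $t$. The entries are Lipschitz in $t$ with constant $T^C\max_S|g_k|$, so a union bound over polynomially many times gives it for all $t$.

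For fixed $t'$, the map
\[
L^2\ni\rho\mapsto\one_{t>t'}\,\Pi\big(Z(t)\,\mu\, m_{\mu(t-t')}(-i\nabla)\rho\big)\in Y
\]
has a tensor with the same bound, summed over both signs. Its norm is thus $\lessapprox\mu^{1/2}$, again uniformly in $t'$. Integrating in $t'$ gives the second bound.
\end{proof}

\subsection{The averaged equation}
The linearization of $\cN$ at $Z$ is $\cL=\cL_1+\cL_2+\cL_3$, where
\[
\cL_1h=\cN(h,Z,Z),\qquad\cL_2h=\cN(Z,h,Z),\qquad\cL_3h=\cN(Z,Z,h).
\]
We have $\E\cL_2=0$ because $\E g_pg_q=0$, and $\E\cL_3=0$ because $m_z(0)=0$. The kinetic equation comes from $\cM=\E\cL_1$.

\begin{lem}\label{lem:mean}
We have $\|\Pi\cM\|_{X\to Y}\lesssim\Gamma^{-1}$ and $\|\cM Z-\cD Z\|_{Y,*}\lessapprox\mu^{-1}$.
\end{lem}
\begin{proof}
Write $\hat h(t,k)=e^{-iT|k|^2t}y_k(t)$. Then $\cM$ maps $y_k$ to $i\mu\int_0^tM_k(t,t')y_k(t')\dd t'$, where, with $z=\mu(t-t')$,
\[
M_k(t,t')=\nu^2\sum_{k'}m_z(k-k')e^{iz(s_k-s_{k'})}A_{k'}(t)\overline{A_{k'}(t')}.
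\]
Let $|k|\le2$. The summand is a smooth, compactly supported function of $k'$, and each derivative costs $O(T)$. By Poisson summation and \eqref{eq:small}, up to an error $O(T^{-N})$,
\[
M_k(t,t')=\frac12\iint e^{iz(s_k-s')}\Big[|k'|\,m_z(k-k')A(t,s',\om')\overline{A(t',s',\om')}\Big]\dd s'\dd\om',
\]
where $k'=\sqrt{1+\alpha s'}\,\om'$. Recall that $\alpha\le\mu^{-1}$ and $z\le\mu\tau$. By \eqref{eq:symbol}, the bracket differs from $m_z(\om_k-\om')F(t,s',\om')$ by $O(\jb z/\mu)$ in every $C^n$ norm with respect to $s'$. Integration by parts in $s'$ gives
\begin{equation}\label{eq:markov}
M_k(t,t')=\frac12\iint e^{iz(s_k-s')}m_z(\om_k-\om')F(t,s',\om')\dd s'\dd\om'+O(\mu^{-1}\jb z^{-3})
\end{equation}
for $k\in S$, where we used $k=\om_k+O(\alpha)$. For general $|k|\le2$ the same argument applies with $k$ in place of $\om_k$. In particular $|M_k|\lesssim\jb z^{-3}$ for $|k|\le2$. On these frequencies $\cM$ is therefore bounded on $L^2(e^{-2\Gamma t}\dd t)$, and Lemma~\ref{lem:XY} gives the bound $\Gamma^{-1}$.

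Let $2<|k|\le K$. Then $\theta=T\Omega(k,k')\ge T$ for all $k'\in S$, and
\[
\sum_j\lambda_j^{-1}\jb{\theta-\pi j/\tau}^{-2}\lesssim T^{-1}.
\]
We expand $y_k$ in the functions $e^{\Gamma t}\chi_j$, integrate by parts in $t'$ for each $k'$, and use the Cauchy--Schwarz inequality in $j$. This bounds the norm from $X$ to $L^2L^2$ on these frequencies by $\lessapprox\mu T^{-1/2}=(\alpha\mu)^{1/2}$. The first claim follows.

Finally, $A_k(t')=A_k(t)+O(z/\mu)$. So \eqref{eq:markov} gives, for $k\in S$,
\[
i\mu\int_0^tM_k(t,t')A_k(t')\dd t'=i\Phi(t,s_k,\om_k)A_k(t)+O\big(\mu^{-1}+\jb{\mu t}^{-2}\big).
\]
The main term is $\partial_tA_k$. The error has norm $O(\mu^{-1/p'})$ in $L^{p'}_t$. Lemma~\ref{lem:XY} with $p$ large and $\nu^2\#S\lesssim1$ give the second claim.
\end{proof}

\subsection{The linearized equation}
The next estimate is the main step. It is essential that it contains no factor $\log T$.

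\begin{prop}\label{prop:L}
With overwhelming probability, $\|\Pi\cL\Pi\|_{X\to Y}\lesssim\Gamma^{-1}$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:mean} it suffices to treat $\cL_i-\E\cL_i$. This is a matrix chaos of order two, acting on the conjugated coefficients of $h$ when $i=2$. Its matrix indices are $(j,k_0)$ and $(j',k_i)$. The other two frequencies are random indices and lie in the support of $A$. For fixed $j,j'$ the tensor has the form \eqref{eq:tensor}, where $\phi$ and $\psi$ are products of factors $e^{\pm\Gamma t}$, $A_k$ and $\overline{A_k}$. The flattenings which enter $\sigma$ are
\[
\begin{array}{c|c|c}
i&\text{random indices}&\text{flattenings}\\\hline
1&k_2,k_3&[0],\ [1],\ [02],\ [03]\\
2&k_1,k_3&[0],\ [2],\ [01],\ [03]\\
3&k_1,k_2&[0],\ [3],\ [01],\ [02]
\end{array}
\]
By Lemma~\ref{lem:flat} and Remark~\ref{rem:j}, we have $\sigma\lessapprox\delta^{1/8}$ for $i=1$. The same holds for $i=2,3$ on the set $|k_0-k_1|>\alpha$. By Lemma~\ref{lem:chaos} these parts have norm $\lessapprox\delta^{1/8}$.

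It remains to treat $i=2,3$ on the set $|k_0-k_1|=|k_3-k_2|\le\alpha$. There all four frequencies lie in $S$, so every flattening except $[01]$ is $\lessapprox\delta^{1/8}$. Since $[01]$ separates the matrix indices, we get $v\lessapprox\delta^{1/8}$. By the second bound in Lemma~\ref{lem:chaos} it is enough to show that $[01]$, including its time indices, has norm $O(\Gamma^{-1})$.

This flattening is a direct sum over $\zeta=k_0-k_1=k_3-k_2$. Fix $\zeta$ and write $p=k_1$, $q=k_2$. We test the block with two unit vectors and carry out the sums over $j$ and $j'$. This produces functions $x_p(t)$ and $y_q(t)$ with
\[
\|x\|_{L^2_t\ell^2}+\|y\|_{L^2_t\ell^2}\lesssim\Gamma^{-1/2}.
\]
The exponential weights combine to $e^{-\Gamma(t-t')}\le1$ if $i=2$, and to $1$ if $i=3$. Hence we must bound
\begin{equation}\label{eq:form}
\frac T{L^3}\int_0^\tau\!\!\int_0^t\Big|\sum_{p,q\in S}m_{\mu(t-t')}(p-q)\,\mathsf x_p(t,t')\,\mathsf y_q(t,t')\Big|\dd t'\dd t,
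\end{equation}
where
\begin{align*}
\mathsf x_p&=e^{iT(|p+\zeta|^2t-|p|^2t')}\,x_p(t)A_p(t'),\\
\mathsf y_q&=e^{-iT(|q+\zeta|^2t-|q|^2t')}\times\begin{cases}y_q(t')A_{q+\zeta}(t),&i=2,\\ y_q(t)\overline{A_q(t')},&i=3.\end{cases}
\end{align*}

Tile $\R^3$ by cubes $Q$ of side $\mu^{-1}$. As $\alpha\le\mu^{-1}$, only $O(\mu^2)$ of them meet $S$. By \eqref{eq:symbol}, for $z\le\mu\tau$ the symbol $m_z$ is smooth at scale $\mu^{-1}$. Cutting it off and expanding in a Fourier series gives
\[
m_z(p-q)=\sum_{n\in\Z^3}c_n^{Q,Q'}(z)\,e^{i\mu n\cdot(p-q)},\qquad|c_n^{Q,Q'}(z)|\lesssim\jb n^{-4},
\]
for $p\in Q$ and $q\in Q'$. Each cube contains $O(L^3\mu^{-2}T^{-1})$ points $p\in S$ with $T|p|^2$ in a given unit interval. This implies the large sieve inequality
\begin{equation}\label{eq:sieve}
\int_0^\tau\Big|\sum_{p\in Q\cap S}d_pA_p(t')e^{-iT|p|^2t'}\Big|^2\dd t'\lesssim\frac{L^3}{\mu^2T}\sum_{p\in Q}|d_p|^2 .
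\end{equation}
To see this with $A_p$ replaced by $1$, majorize $\one_{[0,\tau]}$ by a smooth bump, expand the square and apply Schur's test. The general case follows from $A_p(t')=A_p(0)+\int_0^{t'}\partial_tA_p$ and Minkowski's inequality.

In each of $\mathsf x_p$ and $\mathsf y_q$, the test function depends on only one of the two times. We fix that time and apply \eqref{eq:sieve} in the other one, with the cube $Q'+\zeta$ in the case of $\mathsf y_q$ and $i=2$. By the Cauchy--Schwarz inequality in $(t,t')$, and then over the $O(\mu^2)$ cubes, \eqref{eq:form} is at most a constant times
\[
\frac T{L^3}\cdot\frac{L^3}{\mu^2T}\sum_{Q,Q'}\|x\|_{L^2_t\ell^2(Q)}\|y\|_{L^2_t\ell^2(Q')}\lesssim\|x\|_{L^2_t\ell^2}\|y\|_{L^2_t\ell^2}\lesssim\Gamma^{-1}.\qedhere
\]
\end{proof}

\section{Multilinear estimates and the approximate solution}\label{sec:multi}

We write $f_0=\cN(Z)-\cD Z$ and $\cQ(y)=\cN(Z+y)-\cN(Z)-\cL y$. Then $Z+y$ solves \eqref{eq:U} if and only if $\cD y=f_0+\cL y+\cQ(y)$ and $y(0)=0$.

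\subsection{The source term}
\begin{lem}\label{lem:source}
We have $\|f_0\|_{Y,*}\lessapprox\delta$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:mean} it suffices to bound $\cN(Z)-\cM Z$. Its coefficient with index $(j,k_0)$ is
\[
\nu\sum_{k_1,k_2,k_3\in S}\cT^j\,g_{k_1}\big(\overline{g_{k_2}}g_{k_3}-\one_{k_2=k_3}\big),
\]
with $\cT^j$ as in \eqref{eq:tensor}. Since $\cT^j$ vanishes for $k_1=k_2$, the random variables in this sum are Wick products. They are orthogonal up to the exchange of $k_1$ and $k_3$. The sum over $k_0$ of the variances is therefore
\[
\lesssim\nu^2\sum_{k_0,\dots,k_3}|\cT^j|^2\le\nu^2\,\#S\,\|\cT^j\|_{[3]}^2\lessapprox\alpha
\]
by Lemma~\ref{lem:flat}(1). We sum this with the weights $\lambda_j^{-1}$ over $|j|\le T^4$. The remaining $j$ contribute $\lessapprox\mu T^{-2}$ to the norm, because the norm in $L^2L^2$ is $\lessapprox\mu$ in mean square.
\end{proof}

\subsection{Quadratic and cubic terms}
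\begin{lem}\label{lem:Q}
Let $y,y'$ be polynomial fields with $\|y\|_{X,*}+\|y'\|_{X,*}\lessapprox\delta$. Then
\begin{align*}
\|\cQ(y)-\cQ(y')\|_{Y,*}&\lessapprox\mu^{1/2}\delta\,\|y-y'\|_{X,*},\\
\|\cQ(y)-\cQ(y')\|_{L^2L^2,*}&\lessapprox\mu\,\|y-y'\|_{X,*}.
\end{align*}
\end{lem}
\begin{proof}
For polynomial fields $y_i$, Lemma~\ref{lem:poly}(1) gives
\begin{equation}\label{eq:crude}
\|\cN(y_1,y_2,y_3)\|_{L^2L^2,*}\lessapprox\mu\prod_i\|y_i\|_{L^2L^2,*}.
\end{equation}
This proves the second bound. It also handles the cubic term in the first bound, since $\mu\delta^2\le\mu^{1/2}\delta$. By Minkowski's inequality and Lemma~\ref{lem:XY},
\begin{equation}\label{eq:Lp}
\big\|\|y_i(t)\|_*\big\|_{L^p_t}\lessapprox\|y_i\|_{X,*}\qquad(2\le p<\infty).
\end{equation}
Lemmas~\ref{lem:wave} and \ref{lem:poly}(2) give $\|\cK_\pm(\bar Zy_1)(t)\|_*\lessapprox\mu^{1/2}\|y_1\|_{X,*}$, and likewise for the conjugate. By Lemma~\ref{lem:poly}(1), the terms $\cN(y_1,Z,y_2)$ and $\cN(Z,y_1,y_2)$ thus have norm $\lessapprox\mu^{1/2}\|y_1\|_{X,*}\|y_2\|_{X,*}$. The same lemmas and \eqref{eq:Lp} with $p=4$ give
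\[
\|\cN(y_1,y_2,Z)\|_{Y,*}\lessapprox\mu^{1/2}\|y_1\overline{y_2}\|_{L^2L^2,*}\lessapprox\mu^{1/2}\|y_1\|_{X,*}\|y_2\|_{X,*}.
\]
The first bound follows by multilinearity.
\end{proof}

\subsection{The approximate solution}
For $\tU=Z+y$ we put $\tW=\cK(|\tU|^2)$ and $R=\cD\tU-\cN(\tU)$. The linearization of $\cN$ at $\tU$ is
\[
\tL h=i\tW h+i\cK\big(2\Re(\overline{\tU}h)\big)\tU .
\]

\begin{prop}\label{prop:app}
For every $B>0$ there is a polynomial field $y$ with $y(0)=0$ and $\|y\|_{X,*}\lessapprox\delta$ such that, for every $\eta>0$, with overwhelming probability
\begin{gather}
\delta^{-1}|y|+|\tU|+\mu^{-1}|\tW|+\mu^{-2}|\partial_t\tW|\le T^\eta\quad\text{everywhere},\label{eq:sup}\\
\|R\|_{L^2L^\infty}\le T^{-B},\qquad\|\Pi\tL\Pi\|_{X\to Y}\lesssim\Gamma^{-1}.\label{eq:res}
\end{gather}
\end{prop}
\begin{proof}
Define $y_0=0$ and
\[
y_{m+1}=\sum_{n<n_0}(\cI\cL)^n\cI\big(f_0+\cQ(y_m)\big).
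\]
The degrees satisfy $d_{m+1}\le3d_m+2n_0+3$. For bounded $m$ all terms are therefore polynomial fields, and $\Pi$ acts on them as the identity. By Proposition~\ref{prop:L} and Lemma~\ref{lem:poly}(2), the operator $\cI\cL$ multiplies the norm $\|\cdot\|_{X,*}$ of such fields by at most $C/\Gamma$. Lemmas~\ref{lem:source} and \ref{lem:Q} now give, by induction,
\[
\|y_m\|_{X,*}\lessapprox\delta,\qquad\|y_{m+1}-y_m\|_{X,*}\lessapprox(\mu^{1/2}\delta)^m\delta .
\]
For $y=y_{m+1}$ the residual is
\[
R=\cQ(y_m)-\cQ(y_{m+1})-\cL(\cI\cL)^{n_0-1}\cI\big(f_0+\cQ(y_m)\big).
\]
By Lemma~\ref{lem:Q}, \eqref{eq:crude}, \eqref{eq:small} and \eqref{eq:n0}, we can make $\|R\|_{L^2L^2,*}$ smaller than any given power of $T$ by choosing $m$ large, independently of $T$. As $R$ has polynomially many Fourier modes, \eqref{eq:hyper} gives the first bound in \eqref{eq:res}.

The bound \eqref{eq:sup} follows from Lemma~\ref{lem:poly}(1), (3) and \eqref{eq:Lp}. The required polynomial bounds on time derivatives come from the equations
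\[
\cD\tU=\cN(\tU)+R,\qquad\partial_t^2\tW=\mu^2\Delta(\tW-|\tU|^2).
\]
As in the proof of Lemma~\ref{lem:Q}, we have $\|(\tW-\cK|Z|^2)(t)\|_*\lessapprox\mu^{1/2}\delta$. So also $|\tW-\cK|Z|^2|\le T^\eta\mu^{1/2}\delta$ everywhere, with overwhelming probability.

Now $(\tL-\cL)h$ is the sum of $i(\tW-\cK|Z|^2)h$, of
\[
\cN(h,Z,y)+\cN(h,y,Z)+\cN(h,y,y),
\]
and of the same three terms with the first two arguments exchanged. Lemma~\ref{lem:wave} and the pointwise bounds give
\[
\|\Pi(\tL-\cL)\Pi\|_{X\to Y}\lessapprox T^{2\eta}(\mu^{1/2}\delta+\mu\delta^2).
\]
We may assume that $\eta$ is small. Then \eqref{eq:small} and Proposition~\ref{prop:L} give the second bound in \eqref{eq:res}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We begin with two deterministic statements. Fix $B\ge100$ such that $L^{3/2}T^{-B/2}\le T^{-20}$. Fix $\eta>0$ much smaller than the constant $c$ in \eqref{eq:small}, and a realization for which \eqref{eq:sup} and \eqref{eq:res} hold. The frequencies of $\tU$ and $R$ are at most $K_0=O(n_0)$, and $K_0\le K_1/10$ for $K_1=\log T$. In the next two proofs all time norms are taken over an interval $[0,t_*]\subset[0,\tau]$.

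The first statement extends linear stability to all frequencies. It uses a normal form of the kind introduced for \eqref{eq:Z} in \cite{GN}.

\begin{lem}\label{lem:stab}
Let $h\in C([0,t_*],H^2)\cap C^1([0,t_*],L^2)$ solve $\cD h=\tL h+\varrho$ with $h(0)=0$. Then $\|h\|_{L^\infty L^2}\le T^2\|\varrho\|_{L^2L^2}$.
\end{lem}
\begin{proof}
Write $\mathsf h=\|h\|_{L^\infty L^2}$ and $\|\varrho\|=\|\varrho\|_{L^2L^2}$. From \eqref{eq:sup} and Bernstein's inequality we get
\begin{equation}\label{eq:Hminus}
\|\tL h\|_{L^\infty H^{-1}}\lesssim T^{3\eta}\mu\,\mathsf h .
\end{equation}

\emph{Low frequencies.} Let $P_n$ be the projection to $|k|\le nK_1$, and let $X_*$ be the restriction of $X$ to $[0,t_*]$. Since $\cI\tL$ is causal, \eqref{eq:res} gives $\|\Pi\cI\tL\Pi\|_{X_*\to X_*}\le C/\Gamma$. Moreover $P_n\tL=P_n\tL P_{n+1}$ and $(n_0+1)K_1\le K$. Hence
\[
\|P_nh\|_{X_*}\le\frac C\Gamma\|P_{n+1}h\|_{X_*}+C\|\varrho\|\qquad(1\le n\le n_0).
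\]
By \eqref{eq:Hminus} we have $\|P_{n_0+1}h\|_{X_*}\lesssim T\mathsf h+\|\varrho\|$. Iterating and using \eqref{eq:n0}, we find $\|P_1h\|_{X_*}\lesssim T^{-10}\mathsf h+\|\varrho\|$. Consequently
\[
\|\cK(\overline{\tU}P_1h)\|_{L^\infty L^2}\lesssim T^{-9}\mathsf h+T\|\varrho\| .
\]

\emph{High frequencies.} For $f$ with frequencies at most $K_0$ define
\[
\Theta(f,h)=\sum_{n\ge0}\Delta^n\bar f\cdot\Delta^{-n-1}(1-P_1)h .
\]
Bernstein's inequality gives $\|\Delta^nf\|_{L^\infty}\le(3K_0^2)^n\|f\|_{L^\infty}$. So the series converges geometrically, and $\|\Theta(f,h)\|_{H^l}\lesssim\|f\|_{L^\infty}\|h\|_{H^{l-2}}$ for $l=0,1,2$. When we differentiate in time, the terms from $iT\Delta$ telescope, and we obtain
\[
iT\,\overline{\tU}(1-P_1)h=\partial_t\Theta(\tU,h)-\Theta(\cD\tU,h)-\Theta(\tU,\cD h).
\]
Since $h(0)=0$, integration by parts gives
\[
\cK\partial_t\Theta(\tU,h)(t)=\mu^2\int_0^t|\nabla|^2\cos(\mu(t-t')|\nabla|)\,\Theta(\tU,h)(t')\dd t'.
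\]
We also have $\|\cD\tU\|_{L^1L^\infty}\lesssim T^{2\eta}\mu$. Together with \eqref{eq:Hminus} and $\mu^2/T=\alpha\mu$, this yields
\[
\|\cK(\overline{\tU}(1-P_1)h)\|_{L^\infty L^2}\lesssim T^{4\eta}\alpha\mu\,\mathsf h+\|\varrho\| .
\]

As $\tW$ is real, the $L^2$ estimate for the Schr\"odinger equation now gives
\[
\mathsf h\lesssim T^\eta\|\cK(\overline{\tU}h)\|_{L^\infty L^2}+\|\varrho\|\lesssim T^{5\eta}\alpha\mu\,\mathsf h+T^{1+\eta}\|\varrho\| .
\]
The first term on the right is absorbed by \eqref{eq:small}.
\end{proof}

\begin{prop}\label{prop:det}
The solution $U$ of \eqref{eq:U} exists on $[0,\tau]$, and $\|U-\tU\|_{L^\infty H^2}\lesssim T^{4-B}$.
\end{prop}
\begin{proof}
By \cite[Theorem~1.1]{K}, the system \eqref{eq:Z} is locally wellposed in $H^2\times H^1\times L^2$ on every three-dimensional torus, with an existence time depending only on the norm of the data. Put
\[
h=U-\tU,\qquad w=\cK\big(2\Re(\overline{\tU}h)+|h|^2\big),\qquad W=\tW+w .
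\]
Assume that $\mathsf H:=\|h\|_{L^\infty H^2}\le T^{-B/2}$ on $[0,t_*]$. By continuity it suffices to prove $\mathsf H\lesssim T^{4-B}$ and to bound $(w,\partial_tw)$ in $H^1\times L^2$.

With our normalization, $\|h\|_{L^\infty}\lesssim L^{3/2}\mathsf H\le T^{-20}$ and $\||h|^2\|_{H^l}\lesssim T^{-20}\|h\|_{H^l}$ for $l=1,2$. Hence
\begin{equation}\label{eq:w}
\|w\|_{L^\infty H^{l-1}}\lesssim T^{2\eta}\mu\|h\|_{L^\infty H^l}\quad(l=1,2),\qquad\|\partial_tw\|_{L^\infty L^2}\lesssim T^{2\eta}\mu^2\mathsf H .
\end{equation}
We have $\cD h=\tL h+\varrho$ with $\varrho=i\cK(|h|^2)\tU+iwh-R$. Lemma~\ref{lem:stab} gives
\begin{equation}\label{eq:h}
\mathsf h:=\|h\|_{L^\infty L^2}\lesssim T^{2-B}+T^{-17}\mathsf H .
\end{equation}

To control two derivatives we differentiate in time, as in \cite{OT}. The function
\[
q=\partial_th+R=i(T\Delta h+Wh+w\tU)
\]
vanishes at $t=0$ and solves
\[
\partial_tq-i(T\Delta+W)q=-i(T\Delta+W)R+i(\partial_tW)h+i(\partial_tw)\tU+iw\,\partial_t\tU .
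\]
We apply the $L^2$ estimate, which at this regularity is justified by difference quotients in time. Using \eqref{eq:sup}, \eqref{eq:res}, \eqref{eq:w}, the bound $\|\partial_t\tU\|_{L^1L^\infty}\lesssim T^{1+2\eta}$, and $\|h\|_{H^1}^2\le\mathsf h\mathsf H$, we get
\[
\|q\|_{L^\infty L^2}\lesssim T^{2-B}+T^{3\eta}\mu^2\mathsf H+T^2(\mathsf h\mathsf H)^{1/2}.
\]
By the definition of $q$ we also have $T\|\Delta h\|_{L^2}\lesssim\|q\|_{L^2}+T^{3\eta}\mu\mathsf H$. Therefore
\[
\mathsf H\lesssim\mathsf h+T^{1-B}+T^{3\eta}\alpha\mu\,\mathsf H+T(\mathsf h\mathsf H)^{1/2}.
\]
By \eqref{eq:small} this implies $\mathsf H\lesssim T^2\mathsf h+T^{1-B}$, and \eqref{eq:h} gives $\mathsf H\lesssim T^{4-B}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be the event of Proposition~\ref{prop:app}, taken with a much smaller $\eta$ than in the theorem. Proposition~\ref{prop:det} gives existence and $\|U-\tU\|_{L^\infty L^\infty}\lesssim T^{-20}$. Part (1) then follows from \eqref{eq:sup}.

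We have $\E|\hat Z(t,k)|^2=\nu^2F(t,s_k,\om_k)$. The sum in (2) is therefore at most
\[
\E\big[\one_G\|U-Z\|_{L^2}(\|U\|_{L^2}+\|Z\|_{L^2})\big]+\E\big[\one_{G^c}\|Z\|_{L^2}^2\big],
\]
and (2) follows from (1).

For (3), note that
\[
\frac{\mathcal E(Tt,\xi)}{\alpha\ep^2}=\frac1{4\mu}\sum_\pm\big|\widehat{\cK_\pm|U|^2}(t,\xi)\big|^2 .
\]
First replace $U$ by $Z$ and drop $\one_G$. By Wick's formula, with $z=\mu(t'-t'')$ and $\xi=k-k'$, the left-hand side of (3) becomes
\begin{multline*}
\frac\mu2\int_0^t\!\!\int_0^t\nu^4\sum_{k,k'}\varphi(\xi)|\xi|^2\cos(z|\xi|)\,e^{-iz(s_k-s_{k'})}\\
\times A_k(t')\overline{A_k(t'')}\,\overline{A_{k'}(t')}A_{k'}(t'')\dd t'\dd t''.
\end{multline*}
The symbol $\varphi(\xi)|\xi|^2\cos(z|\xi|)$ satisfies \eqref{eq:symbol}. So the sum over $k'$ can be evaluated as in \eqref{eq:markov}, and the double sum, including the factor $\nu^4$, is $O(\jb z^{-3})$. By dominated convergence in $(t',z)$ the expression tends to
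\[
\frac18\int_0^t\!\!\int_\R\Big(\iiiint\varphi(\om-\om')r^2\cos(zr)e^{-iz(s-s')}F(s,\om)F(s',\om')\dd s\dd s'\dd\om\dd\om'\Big)\dd z\dd t',
\]
where $F$ is taken at time $t'$. The integral over $z$ produces $\pi$ times the sum of the Dirac masses at $s-s'=\pm r$. The two contributions are equal, and we obtain the claimed limit.

Taking $\varphi=1$ on $|\xi|\le3$ shows that $\|\cK_\pm|Z|^2(t)\|_*\lesssim\mu^{1/2}$. As in the proof of Lemma~\ref{lem:Q}, we have $\|\cK_\pm(|\tU|^2-|Z|^2)(t)\|_*\lessapprox\mu^{1/2}\delta$. The contributions of $U-\tU$ and of $G^c$ are $O(T^{-1})$. Hence the two replacements do not change the limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lines}]
For $F=F(t,s)$, equation \eqref{eq:kin} reads
\[
\partial_tF(s)=\pi^2F(s)\int\kappa(s'-s)F(s')\dd s',\qquad\kappa(x)=x|x|\one_{|x|<2}.
\]
Since $\kappa$ is odd, $\int F$ is conserved. Since $\kappa$ is bounded, $F$ then grows at most exponentially and is global. By Theorem~\ref{thm:main}(1) and the law of large numbers, the inner limit in the corollary is $2\pi\int\varphi(s)F(t,s)\dd s$.

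For nondecreasing $\varphi\in C^1$ we have
\[
\frac{\mathrm d}{\mathrm dt}\int\varphi F=-\frac{\pi^2}2\iint\kappa(s'-s)\big(\varphi(s')-\varphi(s)\big)F(s)F(s')\dd s\dd s'\le0 .
\]
Every $C^1$ function is a difference of two such functions, and the support of $F$ is fixed. Thus $F(t)$ converges weakly to a nonzero, compactly supported measure $F_\infty$. The choice $\varphi(s)=s$ shows that
\[
\iint|s-s'|^3\one_{|s-s'|<2}\,F(t,s)F(t,s')\dd s\dd s'
\]
is integrable in time. The kernel is lower semicontinuous, so $F_\infty\otimes F_\infty$ vanishes on the open set $0<|s-s'|<2$. Distinct points of the support of $F_\infty$ are therefore at distance at least $2$, and $2\pi F_\infty$ is a finite sum of point masses $m_j$ at points $\sigma_j$.
\end{proof}

\end{document}
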